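\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,url}
\usepackage[colorlinks=true]{hyperref}

\def\Spec{{\rm Spec}}
\def\Frac{{\rm Frac}}
\def\RZ{{\rm RZ}}
\def\trdeg{{\rm tr.deg}}
\def\calO{{\mathcal O}}
\def\calI{{\mathcal I}}
\def\calJ{{\mathcal J}}
\def\calL{{\mathcal L}}
\def\gta{{\mathfrak a}}
\def\gtd{{\mathfrak d}}
\def\gtj{{\mathfrak j}}
\def\gtm{{\mathfrak m}}
\def\bbA{{\mathbb A}}
\def\bbF{{\mathbb F}}
\def\bbG{{\mathbb G}}
\def\bbP{{\mathbb P}}
\def\bbQ{{\mathbb Q}}
\def\bbR{{\mathbb R}}
\def\bbZ{{\mathbb Z}}
\def\om{{\overline m}}
\def\wt{\widetilde}
\def\veps{\varepsilon}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}

\begin{document}

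\title[Stable patching of local uniformizations]{On Riemann-Zariski spaces and stable patching of local uniformizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zariski's patching of local uniformizations is known only up to dimension three. We prove a patching theorem in all dimensions and characteristics, at the price of adding variables. If every valuation centered on a variety $X$ can be uniformized with normal crossings, then some modification of $X$ factors through a smooth variety birational to $X\times\bbA^n$. No resolution or principalization in lower dimensions is assumed. As applications, we obtain an unconditional global form of Temkin's inseparable local uniformization, and show that every perfect Pr\"ufer domain is a filtered colimit of smooth $\bbF_p$-algebras.
\end{abstract}

\maketitle

\section{Introduction}
Zariski introduced the space of valuations of a function field in order to split desingularization into two steps: uniformize each valuation, and then patch the finitely many local solutions supplied by quasi-compactness. Temkin and Tyomkin \cite{TT} follow the same two steps to prove Nagata's compactification theorem for algebraic spaces. Their patching works in any dimension, because the property being patched survives admissible blow ups. Smoothness does not survive blow ups, and the patching step of desingularization has been carried out only up to dimension three.

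The aim of this paper is to carry it out in all dimensions in a {\em stable} form, in which one is allowed to add variables. The results are (i) a local-to-global principle on Riemann-Zariski spaces, (ii) the implication from local uniformization to a global smoothing of a variety, (iii) a global form of inseparable local uniformization, and (iv) an application to Pr\"ufer domains.

\subsection{The patching problem}

\subsubsection{The classical case}
Zariski proved local uniformization in characteristic zero \cite{Zar40}, and deduced resolution of threefolds from it \cite{Zar44}. His patching argument also underlies resolution of threefolds in positive characteristic, due to Abhyankar \cite{Abh} (see also \cite{Cut}) and to Cossart and Piltant \cite{CP}. It was axiomatized by Piltant \cite{Pil}. Besides local uniformization, it uses principalization of ideals on regular threefolds and factorization of birational morphisms of regular surfaces. In higher dimensions it is not known whether local uniformization implies resolution. We refer to \cite{NS} for a survey of the local problem.

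\subsubsection{Adding variables}
In N\'eron-Popescu desingularization \cite{Ner, Pop} one factors a homomorphism of rings through a smooth algebra of larger dimension. Local uniformization implies that valuation rings admit such factorizations, i.e., they are {\em ind-smooth}. This property is studied in \cite{AD, PopVal}, and Tang \cite{Tang} shows that ind-smoothness of a flat algebra can be tested on a constructible stratification of the base. Passing from the individual valuations to the whole Riemann-Zariski space meets the same difficulty as the classical problem. Finitely many charts cover the space, but gluing two of them creates new singularities, which call for new charts, and so on. Our main task is to break this circle.

\subsection{Main results}
Throughout the paper $k$ is a field, and valuations are additive and trivial on $k$. An {\em snc divisor} is a strict normal crossings divisor with $k$-smooth strata.

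\begin{defin}\label{stabledef}
A valuation $v$ of a field $K\supseteq k$ is {\em stably uniformizable} if for any finitely generated $k$-subalgebra $A\subseteq\calO_v$ and any $0\ne f\in A$, there exist a factorization $A\to C\to\calO_v$ of the inclusion and elements $x_1,\dots,x_r\in C$ such that $(x_1,\dots,x_r)\colon\Spec(C)\to\bbA^r_k$ is smooth and the image of $f$ is a unit times a monomial in the $x_j$.
\end{defin}

If $k$ is perfect and $K/k$ is finitely generated, then local uniformization with normal crossings is the same assertion with the extra requirement that $C$ is a subring of $\calO_v$ with fraction field $K$. Thus it implies stable uniformizability. The following is a special case of Theorem~\ref{varth}.

\begin{theor}\label{introth}
Let $X$ be an integral quasi-projective $k$-scheme, $F\subsetneq X$ a closed subset, and $U$ the smooth locus of $X\setminus F$. Assume that every valuation of $k(X)$ centered on $X$ is stably uniformizable. Then there exist a smooth projective toric variety $N$, an open subscheme $Y$ of a blow up of $X\times N$, and an integral closed subscheme $X'\subseteq Y$ such that

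(i) $Y$ is smooth,

(ii) the preimage of $X\setminus U$ in $Y$ is an snc divisor, and its complement is an open subscheme of $U\times N$,

(iii) $X'\to X$ is projective and birational.
\end{theor}

Completing $Y$ along $X'$, we obtain a regular formal scheme over $X$ whose reduction is a modification of $X$. In this sense, local uniformization implies resolution of singularities up to a formal thickening. The point is that the thickening maps to $X$. The conclusion, required for all projective models of a field, is equivalent to stable uniformizability of all its valuations (Corollary~\ref{equivcor}).

\subsubsection{Unconditional consequences}
By a theorem of Temkin \cite{Tem}, the hypothesis holds for the perfect closure of a function field. Hence any quasi-projective variety over a perfect field has a purely inseparable alteration that factors through a smooth variety (Corollary~\ref{insepcor}). This is a weak form of the conjecture of Abramovich and Oort \cite{AO}, which asks for the alteration itself to be smooth. Recall that the smooth alterations of de Jong \cite{dJ} need not be purely inseparable. We also extend from valuation rings to Pr\"ufer domains the theorem of Antieau and Datta \cite[Proposition~4.1.1]{AD} that perfect valuation rings are ind-smooth (Corollary~\ref{prufcor}).

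\subsubsection{What is not proved}
We fall short of Zariski's problem in its original form. The variety $Y$ has larger dimension than $X$ and is not proper over it, and $X'$ may be singular. We also do not prove local uniformization. Remark~\ref{whyrem} explains where the additional variables are used.

\subsection{Overview of the paper}

\subsubsection{Frames and charts}
In Section~\ref{framesec} we encode a local solution as a subscheme of a toric variety which is transversal to a toric divisor at the center of the valuation. This point of view comes from Teissier's toric approach to uniformization \cite{Tei} and Tevelev's sch\"on subvarieties of tori \cite{Tev}. Its advantage is that transversality survives toric blow ups and the addition of new coordinates.

\subsubsection{Gluing of charts}
In Section~\ref{gluesec} we glue two charts with the help of a third one, which is contained in both and only has to be transversal in a narrow band between them. The gluing is a single blow up of an ideal built from the three charts and piecewise linear cut-off functions. The last step of the argument is a variant of the smoothing lemmas of N\'eron \cite{Ner} and Elkik \cite{Elk}.

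\subsubsection{Main results on patching}
In Section~\ref{mainsec} we cut the Riemann-Zariski space along level sets on which two values have a prescribed transcendental ratio. Abhyankar's inequality bounds the number of successive cuts that can have a common point, and this ends the circle mentioned above. Valuations that no cut separates have a common coarsening, and are treated by induction on its residual transcendence degree. The latter step is in the spirit of the reductions to rank one in \cite{NS1, PopVal}.

\section{Frames and charts}\label{framesec}

\subsection{Valuations}

\subsubsection{The Riemann-Zariski space}
Fix a field extension $K/k$ of finite transcendence degree $d$, and let $\RZ=\RZ(K/k)$ be the set of its valuations. We write $\calO_v$, $\Gamma_v$ and $k(v)$ for the ring, the value group and the residue field of $v$. We always equip $\RZ$ with the {\em constructible} topology, generated by the sets $\{v(f)\ge0\}$ and their complements. This topology is compact. If $\calO_v\subseteq\calO_w$, then $w$ is called a {\em coarsening} of $v$. If in addition $v\ne w$, then $v$ induces a non-trivial valuation on $k(w)$, and hence $\trdeg_kk(v)<\trdeg_kk(w)$.

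\subsubsection{Piecewise linear functions}
A {\em PL function} is a map $v\mapsto g(v)\in\Gamma_v$ of the form $g(v)=\min_iv(f_i)-\min_jv(f'_j)$ with finitely many $f_i,f'_j\in K^\times$. PL functions form a group which is closed under $\min$ and $\max$. The sets $\{g\ge0\}$ and $\{g>0\}$ are open and closed in $\RZ$.

\subsubsection{Slopes}
For $\gamma,\gamma'\in\Gamma_v$ with $\gamma'>0$, set
$$(\gamma:\gamma')=\sup\{q\in\bbQ\mid \gamma\ge q\gamma'\ \text{in}\ \Gamma_v\otimes\bbQ\}\in[-\infty,\infty].$$
The real numbers of this form are called the {\em slopes} of $v$. We say that $S\subseteq\RZ$ has {\em depth at least} $j$ if there exist $j$ algebraically independent real numbers, each of which is a slope of every $v\in S$.

\begin{lem}\label{depthlem}
A set of depth at least $d+1$ is empty.
\end{lem}
\begin{proof}
Let $v\in\RZ$. By Abhyankar's inequality, $\dim_\bbQ(\Gamma_v\otimes\bbQ)\le d$. Let $0=H_0\subset\dots\subset H_s=\Gamma_v$ be the convex subgroups, and choose order embeddings $H_i/H_{i-1}\hookrightarrow\bbR$. Their images generate a field of transcendence degree at most $d$. If $\gamma'\in H_i\setminus H_{i-1}$ and $(\gamma:\gamma')$ is finite, then $\gamma\in H_i$ and $(\gamma:\gamma')$ is the quotient of the images of $\gamma$ and $\gamma'$. So this field contains all slopes of $v$.
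\end{proof}

\subsection{Frames}

\begin{defin}
(1) A {\em frame} is a variety $M=B\times P$ with a point $m\in(T\times P)(K)$, where $B$ is a smooth projective toric $k$-variety with split torus $T$, and $P$ is a product of projective spaces. Its {\em boundary} is the snc divisor $E=(B\setminus T)\times P$. A divisor supported on $E$ is called {\em toric}. The image of $m$ is denoted by $\om\in M$.

(2) A {\em refinement} of $M$ is a frame $M'=B'\times P'$ with a morphism $M'\to M$ that takes $m'$ to $m$, and is the product of a projection $P'=P\times P''\to P$ and of a morphism $B'\to B$ extending a split surjection of tori.
\end{defin}

We use the following standard facts on toric varieties, see \cite[Ch.~I]{KKMS}. Given finitely many homomorphisms from a split torus to the tori of projective toric varieties, the torus has a smooth projective toric compactification to which all of them extend. Any non-zero fractional ideal generated by characters becomes invertible on a suitable such compactification. In particular, two refinements of $M$ have a common refinement over $M$, with torus $T'\times_TT''$.

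Set $\Omega_M=\Omega^1_{M/k}(\log E)$. This is the direct sum of the pullback of $\Omega^1_{P/k}$ and of the free module on the character lattice of $T$. Hence, for a refinement $M'\to M$, {\em the pullback of $\Omega_M$ is a direct summand of $\Omega_{M'}$}.

\subsubsection{Centers}
For $v\in\RZ$, the point $m$ extends to $\Spec(\calO_v)\to M$. The image $c(v)$ of the closed point is the {\em center} of $v$. It is a specialization of $\om$. If an ideal $\calI\subseteq\calO_M$ does not vanish at $\om$, then we write $v(\calI)$ for the value of a generator of $\calI\calO_v$. Choosing a line bundle $\calL$ such that $\calL$ and $\calI\otimes\calL$ are globally generated, one sees that $v\mapsto v(\calI)$ is a PL function. It follows that the valuations centered in a given open subset of $M$ form an open subset of $\RZ$. An effective toric divisor $D$ {\em represents} a PL function $g$ if $v(\calO(-D))=g(v)$ for all $v$.

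\begin{lem}\label{toriclem}
Let $M$ be a frame.

(1) Any PL function $g\ge0$ is represented by an effective toric divisor on a refinement of $M$.

(2) Let effective toric divisors $D$ and $D'$ represent $g$ and $g'$. After a refinement, the following holds for all $v$: if $g(v)\le g'(v)$, then the local equation of $D$ at $c(v)$ divides that of $D'$.
\end{lem}
\begin{proof}
(1) Write $g=\min_iv(f_i)-\min_jv(f'_j)$. Enlarge the torus by new coordinates whose values at $m$ are the $f_i$ and the $f'_j$, and make the two fractional ideals they generate invertible. Their quotient $\calL$ satisfies $v(\calL)=g(v)$. Refine further so that $\calL+\calO$ is invertible. Then locally $\calL\subseteq\calO$ or $\calO\subseteq\calL$, so $\calL\cap\calO$ defines an effective toric divisor representing $\max(g,0)=g$.

(2) Refine so that $\calO(-D)+\calO(-D')$ is invertible. Then one of the two local equations divides the other. If the equation of $D'$ divides that of $D$ and $g(v)\le g'(v)$, then the quotient has value zero, and hence is a unit at $c(v)$.
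\end{proof}

\subsection{Charts}

\begin{defin}
A {\em chart} on a frame $M$ is a closed subscheme $Y\subseteq M$ through which $m$ factors. It is {\em transversal} at $y\in Y$ if its ideal $\calI_{Y,y}$ has generators $z_1,\dots,z_e$ whose differentials are linearly independent in $\Omega_M\otimes k(y)$. It is transversal at a valuation $v$ if it is so at $c(v)$.
\end{defin}

We denote the scheme-theoretic preimage of a chart on a refinement by the same letter, and do the same for ideals and toric divisors.

\begin{lem}\label{translem}
Let $Y$ be a chart on $M$, let $y\in Y$, and let $x=(x_1,\dots,x_r)$ be local equations of the components of $E$ through $y$.

(1) Elements $z_1,\dots,z_e\in\gtm_y$ have independent differentials in $\Omega_M\otimes k(y)$ if and only if $(x,z)\colon M\to\bbA^{r+e}$ is smooth at $y$. The chart $Y$ is transversal at $y$ if and only if $x\colon Y\to\bbA^r$ is smooth at $y$.

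(2) The transversal locus is open in $Y$. It is smooth, and $E$ induces an snc divisor on it.

(3) If $Y$ is transversal at $y$, then its preimage on a refinement is transversal at all points over $y$.

(4) If $W\subseteq Y$ are charts transversal at $y$, then generators of $\calI_{Y,y}$ with independent differentials extend to generators of $\calI_{W,y}$ with independent differentials.
\end{lem}
\begin{proof}
The kernel of $\Omega^1_{M/k}\otimes k(y)\to\Omega_M\otimes k(y)$ has the basis $dx_1,\dots,dx_r$. So (1) is the Jacobian criterion for smoothness over $\bbA^r$, and (2) follows. Assertion (3) holds because the pullback of $\Omega_M$ is a direct summand. In (4), the differential is an injective linear map $\calI_{W,y}/\gtm_y\calI_{W,y}\to\Omega_M\otimes k(y)$, and we apply Nakayama's lemma.
\end{proof}

\subsection{Uniformizable sets}

\begin{defin}
A subset $S\subseteq\RZ$ is {\em uniformizable} if for any chart $Z$ on any frame $M$, there exists a chart $Y\subseteq Z$ on a refinement of $M$ which is transversal at all $v\in S$.
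\end{defin}

\begin{prop}\label{localprop}
If $v$ is stably uniformizable, then the set $\{v\}$ is uniformizable.
\end{prop}
\begin{proof}
Let $Z$ be a chart on $M=B\times P$. Choose an affine neighborhood $\Spec(A)$ of $c(v)$ in the reduced closure of $\om$, lying over an open toric subvariety $\Spec(k[b_1,\dots,b_n])$ of $B$. Then $A\subseteq\calO_v$, the morphism $\Spec(A)\to M$ factors through $Z$, and $f=b_1\cdots b_n$ is non-zero in $A$.

Take $A\to C\to\calO_v$ and $x_1,\dots,x_r$ as in Definition~\ref{stabledef}. Localizing $C$ around the center of $v$ and discarding some $x_j$, we may assume that every $x_j$ vanishes at the center and divides $f$. In particular, the $x_j$ have non-zero images in $K$. They are part of a regular system of parameters at the center, so after localizing again we have $b_i=u_i\prod_jx_j^{a_{ij}}$ with $u_i\in C^\times$ and $a_{ij}\ge0$.

Let $T'=T\times\bbG_m^r$, with coordinates $\xi_j$ on the second factor. The characters $\beta_i=b_i\prod_j\xi_j^{-a_{ij}}$ and $\xi_j$ form a basis, and define a compactification $B_1=(\bbP^1)^{n+r}$ of $T'$. The projection $T'\to T$ extends to a morphism from $B^\circ=\Spec(k[\beta^{\pm1},\xi])\subset B_1$ to $B$. Choose a closed immersion $\Spec(C)\hookrightarrow\bbA^s$. Together with $(\beta_i,\xi_j)=(u_i,x_j)$ and $\Spec(C)\to\Spec(A)\to P$, it defines a closed immersion
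$$\Spec(C)\hookrightarrow B^\circ\times P\times\bbA^s\subset M_1:=B_1\times P\times\bbP^s.$$
The $K$-point of $\Spec(C)$ makes $M_1$ a frame, and the closure $Y_1$ of $\Spec(C)$ is a chart. The boundary components through the center of $v$ are the divisors $\xi_j=0$. Hence $Y_1$ is transversal at $v$ by Lemma~\ref{translem}(1).

Let $B'$ be a smooth projective toric compactification of $T'$ mapping to $B$ and to $B_1$. Then $M'=B'\times P\times\bbP^s$ refines both $M$ and $M_1$. Over $B^\circ\times P\times\bbA^s$, the preimage of $Y_1$ maps to $M$ through $\Spec(C)\to\Spec(A)$, and so it is contained in $Z$. Thus the chart $Y=Y_1\cap Z$ on $M'$ coincides with $Y_1$ near the center of $v$, and is transversal there by Lemma~\ref{translem}(3).
\end{proof}

\section{Gluing of charts}\label{gluesec}

\subsection{Adapted charts}

\subsubsection{The Jacobian ideal}
Let $Z$ be a chart on $M$ which is transversal at $\om$, and let $c$ be its codimension there. Let $\gtj\subseteq\calO_M$ be the ideal generated by $\calI_Z$ and by the coefficients of the forms $df_1\wedge\dots\wedge df_c\in\bigwedge^c\Omega_M$, where the $f_l$ are local sections of $\calI_Z$. Modulo $\calI_Z$ these forms are $\calO_M$-multilinear in the $f_l$, so it suffices to take the $f_l$ from a set of generators. Consequently, the formation of $\gtj$ commutes with refinements. If $Z$ is transversal at a valuation $w$, then it has codimension $c$ at $c(w)$, because $c(w)$ is a specialization of $\om$. In this case $w(\gtj)=0$.

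\begin{defin}
A {\em datum} $(M,Z,\gta,D)$ consists of a chart $Z$ on a frame $M$ which is transversal at $\om$, an ideal $\gta\subseteq\calO_M$ not vanishing at $\om$, and an effective toric divisor $D$ representing the function
$$\delta(v)=v(\gtd),\qquad\text{where }\gtd=\gtj\gta.$$
A chart $Y\subseteq Z$ on a refinement of $M$ is {\em adapted} at $y\in Y$ if it is transversal at $y$ and $\gtd\calO_{Y,y}=\calO(-D)\calO_{Y,y}$. It is adapted at $v$ if it is so at $c(v)$.
\end{defin}

A datum pulls back to a datum on any refinement, with the same function $\delta$. Adaptedness is an open condition on $y$, and it is preserved by refinements. By Lemma~\ref{toriclem}(1), any $Z$ and $\gta$ as above extend to a datum after a refinement.

\begin{lem}\label{adaptlem}
Fix a datum. If $S\subseteq\RZ$ is uniformizable, then there exists a chart adapted at all $v\in S$.
\end{lem}
\begin{proof}
Embed the blow up $Z'$ of $M$ along $\gtd+\calO(-D)$ into some $M\times\bbP^n$. The point $m$ lifts uniquely to $Z'$, so $Z'$ is a chart on a refinement. At the center of any $v$, the pullback of $\gtd+\calO(-D)$ to $Z'$ is principal, and any of its elements of value $\delta(v)$ generates it. Both $\gtd$ and $\calO(-D)$ contain such an element, so they generate the same ideal there. It remains to choose a chart $Y\subseteq Z\cap Z'$ transversal at all $v\in S$.
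\end{proof}

\subsection{The gluing}
The following is the key construction of the paper. Note that its output has the same property as its input $Y_1$, $Y_2$, with respect to the same datum.

\begin{prop}\label{glueprop}
Fix a datum $(M,Z,\gta,D)$. Let $Y_1,Y_2\subseteq Z$ and $W\subseteq Y_1\cap Y_2$ be charts on $M$, let $h$ be a PL function, and let $S\subseteq\RZ$. Assume that for any $v\in S$ with $\delta(v)>0$,

(a) if $h(v)\le0$ then $Y_1$ is adapted at $v$,

(b) if $h(v)\ge0$ then $Y_2$ is adapted at $v$,

(c) if $|h(v)|<\delta(v)$ then $W$ is transversal at $v$.

\noindent Then there exists a chart $Y$ adapted at all $v\in S$. More precisely, after a refinement of $M$, one can take $Y\subseteq M\times\bbP^n$ to be the blow up of the reduced irreducible component of $Z$ through $\om$ along an ideal containing $\calO(-D)$.
\end{prop}
\begin{proof}
Step 1. {\it The construction.} Consider the cut-off functions
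$$a_1=\min(\delta,\max(h,0)),\qquad a_2=\min(\delta,\max(-h,0)).$$
After a refinement, they are represented by effective toric divisors $D_1$ and $D_2$, and the conclusion of Lemma~\ref{toriclem}(2) holds for all pairs among $D,D_1,D_2$. Set
$$\calJ=\calO(-D)+\calO(-D_1)\calI_{Y_1}+\calO(-D_2)\calI_{Y_2}+\calO(-D_1-D_2)\calI_W.$$
Let $\wt M\subseteq M\times\bbP^n$ be the blow up of $M$ along $\calJ$. It is an isomorphism over $M\setminus D$. So $m$ lifts uniquely to $\wt M$, making $M\times\bbP^n$ a refinement. Let $\wt m\in\wt M$ be the image of the lift. Since $Z$ is smooth at $\om$, it has a unique irreducible component through $\om$. Equip it with the reduced structure, and let $Y\subseteq\wt M$ be its strict transform. This is an integral chart contained in the preimage of $Z$.

Fix $v\in S$, and let $y\in M$ and $\wt y\in\wt M$ be its centers. Set $\calO=\calO_{M,y}$ and $\wt\calO=\calO_{\wt M,\wt y}$. Let $x=(x_1,\dots,x_r)$ be local equations of the components of $E$ through $y$, and let $\tau$, $\alpha_1$, $\alpha_2$ be the monomials in $x$ defining $D$, $D_1$, $D_2$ at $y$. We will prove the following:

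\smallskip
$(*)$ {\it One has $\gtd\wt\calO=\tau\wt\calO$, and there exist $g'_1,\dots,g'_c\in\gtm_{\wt y}$ that lie in $\calI_Z\wt\calO[\tau^{-1}]$ and are such that $(x,g')\colon\wt M\to\bbA^{r+c}$ is smooth at $\wt y$.}
\smallskip

Step 2. {\it $(*)$ implies that $Y$ is adapted at $v$.} The ring $\wt\calO/(g')$ is regular, so the ideal $(g')$ is prime. The point $\wt m$ is a generization of $\wt y$, and $\wt M\to M$ is a local isomorphism at it. At $\wt m$ we have $(g')\subseteq\calI_Z=\calI_Y$, and both ideals define smooth subschemes of codimension $c$. So they coincide at $\wt m$. Two prime ideals of $\wt\calO$ with the same proper localization are equal. Hence $Y=V(g')$ near $\wt y$. Therefore $x\colon Y\to\bbA^r$ is smooth at $\wt y$, and $Y$ is transversal there by Lemma~\ref{translem}(1). The condition on $\gtd$ is part of $(*)$.

Step 3. {\it The case $\delta(v)=0$.} Then $\tau$ is a unit, $\wt\calO=\calO$, and $\gtd$ and $\gtj$ are unit ideals at $y$. Since $\calI_{Z,y}\subseteq\gtm_y$, there exist $g'_1,\dots,g'_c\in\calI_{Z,y}$ such that $dg'_1\wedge\dots\wedge dg'_c$ has an invertible coefficient. So $(*)$ follows from Lemma~\ref{translem}(1).

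In the remaining steps $\delta(v)>0$. By symmetry, we may assume that $h(v)\le0$, so that $Y_1$ is adapted at $v$.

Step 4. {\it Coordinates on $\wt M$.} Since $a_1(v)=0$, the monomial $\alpha_1$ is a unit. Since $\calI_{Y_2}\subseteq\calI_W$, we have
$$\calJ_y=(\tau)+\calI_{Y_1,y}+\alpha_2\calI_{W,y}.$$
Also, $a_2(v)\le\delta(v)$, so $\tau=\alpha_2\pi$ for a monomial $\pi$. Choose generators $z=(z_1,\dots,z_e)$ of $\calI_{Y_1,y}$ with independent differentials.

If $|h(v)|\ge\delta(v)$, then $a_2(v)=\delta(v)$ and $\pi$ is a unit, so $\calJ_y=(\tau,z)$. In this case let $z'$ be the empty tuple. Otherwise $W$ is transversal at $y$ by (c), and we extend $z$ to generators $(z,z')$ of $\calI_{W,y}$ with independent differentials, by Lemma~\ref{translem}(4). In both cases $\calJ_y=(\tau,z,\alpha_2z')$, and $(x,z,z')$ is a morphism to an affine space which is smooth at $y$.

The homomorphism $\calO\to\calO_v$ kills $z$ and $z'$, because $m$ factors through every chart, and it does not kill $\tau$. Hence $\wt y$ lies in the open subscheme of $\wt M$ on which $\tau$ generates $\calJ$, and the functions
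$$\zeta_j=z_j/\tau,\qquad\zeta'_j=z'_j/\pi$$
vanish at $\wt y$. Near $y$, the ideal $\calJ$ is pulled back from the affine space with coordinates $(x,z,z')$. The corresponding open subscheme of the blow up of that space is the affine space with coordinates $(x,\zeta,\zeta')$. Blow ups commute with flat base change, so $(x,\zeta,\zeta')$ is a morphism from $\wt M$ to an affine space which is smooth at $\wt y$.

Step 5. {\it The ideal $\gtd$.} Since $Y_1$ is adapted, $\gtd\calO+(z)=(\tau)+(z)$. In $\wt\calO$ this reads $\gtd\wt\calO+\tau\cdot(\zeta)=\tau\wt\calO$. By Nakayama's lemma, $\gtd\wt\calO=\tau\wt\calO$.

Step 6. {\it The equations.} In the regular local ring $\calO_1=\calO/(z)$, the product of the ideals generated by $\gtj$ and $\gta$ is $(\tau)$. Hence $\gtj\calO_1$ is principal. Since the $x_j$ are part of a regular system of parameters of $\calO_1$, it is generated by a monomial $\Delta$ dividing $\tau$. A principal ideal of a local ring is generated by a member of any set of generators. So we can choose $f_1,\dots,f_c\in\calI_{Z,y}$ such that the coefficients of $df_1\wedge\dots\wedge df_c$ generate $\Delta\calO_1$.

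Since $Y_1\subseteq Z$, we can write $f_l=\sum_jA_{lj}z_j$ with a $c\times e$ matrix $A$ over $\calO$. Modulo $(z)$ we have $df_l=\sum_jA_{lj}dz_j$, and the $dz_j$ are part of a basis of $\Omega_M$ at $y$. Thus the $c\times c$ minors of $A$ generate $\Delta\calO_1$. After renumbering the $z_j$, the submatrix $A_0$ formed by the first $c$ columns satisfies $\det(A_0)\equiv u\Delta$ modulo $(z)$ for a unit $u$. By Cramer's rule, the entries of ${\rm adj}(A_0)A$ are zero or, up to sign, $c\times c$ minors of $A$. So, multiplying the column $(f_l)$ by $u^{-1}{\rm adj}(A_0)$, we obtain $g_1,\dots,g_c\in\calI_{Z,y}$ with
$$g_l\equiv\Delta\Big(z_l+\sum_{j>c}C_{lj}z_j\Big)\mod (z)^2$$
for some $C_{lj}\in\calO$. Substituting $z=\tau\zeta$, we see that $g_l=\Delta\tau g'_l$ in $\wt\calO$, where
$$g'_l=\zeta_l+\sum_{j>c}C_{lj}\zeta_j+\frac{\tau}{\Delta}\,q_l,\qquad q_l\in(\zeta)^2.$$
At $\wt y$ we have $dg'_l=d\zeta_l+\sum_{j>c}C_{lj}d\zeta_j$. By Step 4, these differentials and $dx_1,\dots,dx_r$ are linearly independent in $\Omega^1_{\wt M/k}\otimes k(\wt y)$. Together with Step 5, this proves $(*)$.
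\end{proof}

\begin{rem}\label{whyrem}
In the applications $h$ is chosen after $Y_1$, $Y_2$ and $W$. To make it a divisor on a birational model, one would have to blow up that model, and smoothness would be lost. Lemma~\ref{toriclem} introduces new free coordinates instead, which take the required values only at the point $m$. This does not affect transversality, but it increases the dimension of the charts.
\end{rem}

\section{Main results on patching}\label{mainsec}

\subsection{The local-to-global principle}

\begin{theor}\label{patchth}
Let $K/k$ be a field extension of finite transcendence degree, and let $R\subseteq\RZ(K/k)$ be closed in the constructible topology and stable under coarsening. If every $v\in R$ is stably uniformizable, then $R$ is uniformizable.
\end{theor}
\begin{proof}
For $w\in R$, let $R_w$ be the closed set of all $v\in R$ with $\calO_v\subseteq\calO_w$. If $R\ne\emptyset$, then $R=R_w$ for the trivial valuation $w$. So it suffices to prove the following assertion for all $w\in R$ and $j\ge0$.

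\smallskip
$P(w,j)$: {\it Any closed subset $C\subseteq R_w$ of depth at least $j$ is uniformizable.}
\smallskip

We use induction on $\trdeg_kk(w)$ and, for a fixed $w$, descending induction on $j$. The latter starts at $j=d+1$ by Lemma~\ref{depthlem}. Thus we may assume that $P(w,j+1)$ holds, and that $R_{w'}$ is uniformizable for any $w'\in R_w\setminus\{w\}$. Let $C$ be as in $P(w,j)$, and let $\lambda_1,\dots,\lambda_j$ be algebraically independent common slopes of its points. Let $Z$ be a chart on a frame $M$.

Step 1. {\it Setup.} By Proposition~\ref{localprop}, after refining $M$ and replacing $Z$ with a smaller chart, we may assume that $Z$ is transversal at $w$, and hence at $\om$. After one more refinement, extend $Z$ to a datum with $\gta=\calO_M$. Then $\delta(w)=0$. This datum is fixed until the end of the proof.

Set $C^+=C\cap\{\delta>0\}$. Call a closed subset $S\subseteq C^+$ {\em bad} if no chart is adapted at all of its points. It suffices to show that $C^+$ is not bad. Indeed, if $Y_0$ is adapted on $C^+$, then Proposition~\ref{glueprop} with $Y_1=Y_2=W=Y_0$ and $h=0$ gives a chart contained in $Z$ and adapted on the whole of $C$.

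Assume that $C^+$ is bad. The valuations at which a given chart is adapted form an open set. So, by compactness, the intersection of a chain of bad sets is bad. By Zorn's lemma there exists a minimal bad set $S$, and it is non-empty. For $f\in K^\times$, consider the function
$$\rho_f\colon S\to[-\infty,\infty],\qquad\rho_f(v)=(v(f):\delta(v)).$$
It is continuous, since for any $q\in\bbQ$ the set $\{v(f)\ge q\delta(v)\}$ is open and closed.

Step 2. {\it Not all functions $\rho_f$ are constant.} For $v\in S$, let $v'$ be the coarsening of $v$ by the largest convex subgroup of $\Gamma_v$ that does not contain $\delta(v)$. Then
$$\calO_{v'}=\{0\}\cup\{f\in K^\times\mid\rho_f(v)\ge0\}.$$
If all $\rho_f$ are constant, then $w'=v'$ does not depend on $v\in S$. It lies in $R$, and $S\subseteq R_{w'}$. Both $w$ and $w'$ are coarsenings of a point of $S$, and $\delta(w)=0$ while $\delta(w')>0$. Hence $w'\in R_w\setminus\{w\}$, and $R_{w'}$ is uniformizable by the induction assumption. By Lemma~\ref{adaptlem} the set $S$ is not bad, which is a contradiction.

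Step 3. {\it Cutting.} Choose a non-constant $\rho=\rho_f$. Choose a real number $\lambda$ which lies strictly between two values of $\rho$ and is transcendental over $\bbQ(\lambda_1,\dots,\lambda_j)$. The sets $S_1=\{\rho\le\lambda\}$ and $S_2=\{\rho\ge\lambda\}$ are proper closed subsets of $S$. By minimality, there exist charts $Y_1$ and $Y_2$ adapted on $S_1$ and $S_2$, respectively. Pull them back to a common refinement.

The number $\lambda$ is a slope of every point of the closed set $\Sigma=S_1\cap S_2$. So $\Sigma$ has depth at least $j+1$, and is uniformizable by $P(w,j+1)$. Applying this to the chart $Y_1\cap Y_2$ and refining again, we obtain a chart $W\subseteq Y_1\cap Y_2$ which is transversal on $\Sigma$.

Step 4. {\it Gluing.} By compactness of $S$ and continuity of $\rho$, there exists $\veps>0$ such that $Y_1$ is adapted on $\{\rho\le\lambda+\veps\}$, $Y_2$ is adapted on $\{\rho\ge\lambda-\veps\}$, and $W$ is transversal on $\{|\rho-\lambda|\le\veps\}$. Choose integers $a$ and $b$ with $b>2/\veps$ and $|a/b-\lambda|<\veps/2$, and set
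$$h(v)=b\,v(f)-a\,\delta(v).$$
Let $v\in S$. If $h(v)\le0$, then $\rho(v)\le a/b$. If $h(v)\ge0$, then $\rho(v)\ge a/b$. If $|h(v)|<\delta(v)$, then $|\rho(v)-a/b|\le1/b$. Thus conditions (a), (b) and (c) of Proposition~\ref{glueprop} hold on $S$, and there exists a chart adapted on $S$. This contradicts the choice of $S$.
\end{proof}

\subsection{Applications to varieties}

\begin{theor}\label{varth}
Let $X$ be an integral quasi-projective $k$-scheme, $F\subsetneq X$ a closed subset, and $U$ the smooth locus of $X\setminus F$. Let $K/k(X)$ be an algebraic extension such that every valuation of $K$ centered on $X$ is stably uniformizable. Then there exist a smooth projective toric variety $N$, an open subscheme $Y$ of a blow up of $X\times N$, and an integral closed subscheme $X'\subseteq Y$ such that conditions (i) and (ii) of Theorem~\ref{introth} hold, and $X'\to X$ is a projective alteration with $k(X')\subseteq K$.
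\end{theor}
\begin{proof}
Let $Z\subseteq M=\bbP^n$ be a projective closure of $X$. View $M$ as a frame with empty boundary, whose point $m$ is the generic point of $X$ with values in $K$. Since the trivial valuation is stably uniformizable, the ring of any open affine of $X$ embeds into a smooth $k$-algebra. Hence $X$ is geometrically reduced, and $Z$ is smooth, i.e., transversal, at $\om$. Let $\gta$ be the ideal of the closure of $F$. By the Jacobian criterion, the zero locus of $\gtd=\gtj\gta$ on $X$ is $X\setminus U$.

The set $R$ of valuations of $K$ centered on $X$ is the zero set of a PL function, and it is stable under coarsening. So it is uniformizable by Theorem~\ref{patchth}. Extend $Z$ and $\gta$ to a datum on a refinement. By Lemma~\ref{adaptlem}, there exists a chart $Y_0$ adapted on $R$. Apply Proposition~\ref{glueprop} with $Y_1=Y_2=W=Y_0$ and $h=0$. Any refinement of $\bbP^n$ is of the form $\bbP^n\times N$ with $N$ smooth, projective and toric, and the preimage of $Z$ is the integral scheme $Z\times N$. So we obtain a chart $\overline Y$ adapted on $R$, which is the blow up of $Z\times N$ along an ideal containing $\calO(-D)$.

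Let $Y\subseteq\overline Y\times_ZX$ be the open set of points at which $\overline Y$ is adapted. It is smooth. Since $\gtd\calO_Y=\calO(-D)\calO_Y$, the preimage of $X\setminus U$ is the support of $D|_Y$, which is an snc divisor by Lemma~\ref{translem}(2). The blow up is an isomorphism away from $D$, so (ii) holds.

Finally, let $X'$ be the reduced closure in $\overline Y\times_ZX$ of the image of the marked $K$-point. It is projective over $X$, and $k(X)\subseteq k(X')\subseteq K$. Any local ring of $X'$ is dominated by a valuation ring of $K$, and the corresponding valuation lies in $R$. Hence $X'\subseteq Y$.
\end{proof}

Theorem~\ref{introth} is the case $K=k(X)$.

\begin{cor}\label{equivcor}
For a finitely generated field extension $K/k$, the following conditions are equivalent:

(i) Every valuation of $K/k$ is stably uniformizable.

(ii) For any projective model $X$ of $K$ and any closed subset $F\subsetneq X$, some modification of $X$ factors as $X'\to Y\to X$, where $Y$ is smooth and the preimage of $F$ is contained in an snc divisor of $Y$.
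\end{cor}
\begin{proof}
Theorem~\ref{introth} shows that (i) implies (ii). Conversely, let $v$, $A$ and $f$ be as in Definition~\ref{stabledef}. Enlarging $A$, we may assume that $\Frac(A)=K$. Apply (ii) to a projective closure $X$ of $\Spec(A)$ and to the closure of $V(f)$. The morphism $\Spec(\calO_v)\to X$ lifts to $X'$, and hence to $Y$. Take for $\Spec(C)$ a sufficiently small affine neighborhood of the image of the closed point.
\end{proof}

\subsubsection{The limit of modifications}
The Riemann-Zariski space is the limit of the underlying topological spaces of the modifications, and it is asked in \cite{TT} in which finer category this limit should be taken. In the category of pro-objects, its smoothness turns out to be a local question.

\begin{cor}
Let $X$ be an integral separated algebraic space of finite type over $k$. If every valuation of $k(X)$ centered on $X$ is stably uniformizable, then the pro-object formed by all modifications of $X$ is isomorphic to a cofiltered system of smooth $k$-schemes.
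\end{cor}
\begin{proof}
The morphisms from this pro-object to separated algebraic spaces of finite type over $k$ form a cofiltered category, which defines the same pro-object. It suffices to show that any such morphism factors through a smooth quasi-projective scheme. It is induced from a modification of $X$, which may be assumed to be a quasi-projective scheme by Chow's lemma \cite[IV.3.1]{Knu}. Apply Theorem~\ref{introth} to that modification.
\end{proof}

\subsection{Inseparable uniformization}
We use the following result of Temkin \cite[Theorem~1.5.1]{Tem}, stated here over a perfect field $k$. Let $K_0/k$ be finitely generated, $v$ a valuation of $K_0$, $A\subseteq\calO_v$ a finitely generated subalgebra with fraction field $K_0$, and $0\ne f\in A$. Then there exist a finite purely inseparable extension $L/K_0$ and a finitely generated subalgebra $C\supseteq A$ of the valuation ring of $L$, with fraction field $L$, such that $C$ is regular at the center and $f$ is there a unit times a monomial in a regular system of parameters.

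\begin{cor}\label{insepcor}
Let $X$ be an integral quasi-projective scheme over a perfect field of characteristic $p>0$, and $F\subsetneq X$ a closed subset. Then there exist $N$, $Y$ and $X'\subseteq Y$ as in Theorem~\ref{introth}, with (iii) replaced by the condition that $X'\to X$ is a projective purely inseparable alteration.
\end{cor}
\begin{proof}
Let $K$ be the perfect closure of $k(X)$. It contains all purely inseparable extensions of its subfields. Since $k$ is perfect, the parameters in Temkin's theorem define a morphism to an affine space which is smooth near the center. Hence every valuation of $K$ is stably uniformizable, and Theorem~\ref{varth} applies.
\end{proof}

\subsection{Pr\"ufer domains}
Recall that a $k$-algebra is {\em ind-smooth} if it is a filtered colimit of smooth $k$-algebras. Equivalently, any homomorphism to it from a finitely generated $k$-algebra factors through a smooth one.

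\begin{cor}\label{prufcor}
Let $\Lambda$ be a Pr\"ufer domain.

(1) Assume that $\Lambda$ contains $k$, that $K=\Frac(\Lambda)$ has finite transcendence degree over $k$, and that the valuations defined by the local rings of $\Lambda$ are stably uniformizable. Then $\Lambda$ is ind-smooth over $k$.

(2) If $\Lambda$ is perfect of characteristic $p>0$, then it is ind-smooth over $\bbF_p$.
\end{cor}
\begin{proof}
Let $A\subseteq\Lambda$ be a finitely generated subalgebra. It suffices to factor $\Spec(\Lambda)\to\Spec(A)$ through a smooth quasi-projective scheme $Y$. Indeed, by Jouanolou's lemma \cite[Lemme~1.5]{Jou}, some torsor under a vector bundle on $Y$ is an affine scheme, and any morphism from an affine scheme to $Y$ lifts to this torsor. Note also that any $\Frac(\Lambda)$-point of a projective space extends to $\Spec(\Lambda)$, because non-zero finitely generated ideals of $\Lambda$ are invertible.

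(1) The valuation rings of $K$ containing $\Lambda$ are precisely the local rings of $\Lambda$. They form a closed set $R$ stable under coarsening. Let $Z\subseteq\bbP^n$ be a projective closure of $\Spec(A)$, viewed as a chart. By Theorem~\ref{patchth}, there exists a chart $\overline Y\subseteq Z$ on a refinement which is transversal on $R$. The marked point extends to $\Spec(\Lambda)\to\overline Y$, and the image consists of centers of points of $R$. So we can take for $Y$ the transversal locus of $\overline Y$ over $\Spec(A)$.

(2) Apply Corollary~\ref{insepcor} to $X=\Spec(A)$. Since $\Frac(\Lambda)$ is perfect, it contains the function field of $X'$. Since $X'\to X$ is projective, the resulting point extends to an $X$-morphism $\Spec(\Lambda)\to X'\subseteq Y$.
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[Abh66]{Abh}
S.~Abhyankar, \emph{Resolution of singularities of embedded algebraic surfaces}, Academic Press, 1966.

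\bibitem[AO00]{AO}
D.~Abramovich and F.~Oort, \emph{Alterations and resolution of singularities}, Resolution of singularities, Progr. Math., vol.~181, Birkh\"auser, 2000, pp.~39--108.

\bibitem[AD20]{AD}
B.~Antieau and R.~Datta, \emph{Valuation rings are derived splinters}, arXiv:2002.01067.

\bibitem[CP08]{CP}
V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic, I and II}, J. Algebra \textbf{320} (2008), 1051--1082, and \textbf{321} (2009), 1836--1976.

\bibitem[Cut09]{Cut}
S.~D. Cutkosky, \emph{Resolution of singularities for 3-folds in positive characteristic}, Amer. J. Math. \textbf{131} (2009), 59--127.

\bibitem[dJ96]{dJ}
A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Elk73]{Elk}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

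\bibitem[Jou73]{Jou}
J.-P. Jouanolou, \emph{Une suite exacte de Mayer-Vietoris en $K$-th\'eorie alg\'ebrique}, Algebraic $K$-theory I, Lecture Notes in Math., vol.~341, Springer, 1973, pp.~293--316.

\bibitem[KKMS73]{KKMS}
G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math., vol.~339, Springer, 1973.

\bibitem[Knu71]{Knu}
D.~Knutson, \emph{Algebraic spaces}, Lecture Notes in Math., vol.~203, Springer, 1971.

\bibitem[N\'er64]{Ner}
A.~N\'eron, \emph{Mod\`eles minimaux des vari\'et\'es ab\'eliennes sur les corps locaux et globaux}, Publ. Math. IH\'ES \textbf{21} (1964), 5--128.

\bibitem[NS12]{NS1}
J.~Novacoski and M.~Spivakovsky, \emph{Reduction of local uniformization to the rank one case}, arXiv:1204.4751.

\bibitem[NS15]{NS}
J.~Novacoski and M.~Spivakovsky, \emph{On the local uniformization problem}, arXiv:1509.06350.

\bibitem[Pil13]{Pil}
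O.~Piltant, \emph{An axiomatic version of Zariski's patching theorem}, RACSAM \textbf{107} (2013), 91--121.

\bibitem[Pop86]{Pop}
D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115.

\bibitem[Pop19]{PopVal}
D.~Popescu, \emph{N\'eron desingularization of extensions of valuation rings}, with an appendix by K.~\v{C}esnavi\v{c}ius, arXiv:1910.09123.

\bibitem[Tan24]{Tang}
L.~Tang, \emph{Slicing criterion for ind-smooth ring maps}, arXiv:2404.17988.

\bibitem[Tei03]{Tei}
B.~Teissier, \emph{Valuations, deformations, and toric geometry}, Valuation theory and its applications II, Fields Inst. Commun., vol.~33, Amer. Math. Soc., 2003, pp.~361--459.

\bibitem[Tem13]{Tem}
M.~Temkin, \emph{Inseparable local uniformization}, J. Algebra \textbf{373} (2013), 65--119.

\bibitem[TT13]{TT}
M.~Temkin and I.~Tyomkin, \emph{On relative birational geometry and Nagata's compactification for algebraic spaces}, arXiv preprint, November 2013.

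\bibitem[Tev07]{Tev}
J.~Tevelev, \emph{Compactifications of subvarieties of tori}, Amer. J. Math. \textbf{129} (2007), 1087--1104.

\bibitem[Zar40]{Zar40}
O.~Zariski, \emph{Local uniformization on algebraic varieties}, Ann. of Math. (2) \textbf{41} (1940), 852--896.

\bibitem[Zar44]{Zar44}
O.~Zariski, \emph{Reduction of the singularities of algebraic three dimensional varieties}, Ann. of Math. (2) \textbf{45} (1944), 472--542.

\end{thebibliography}

\end{document}
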